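\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\title{The equation of state of the weakly coupled $|\varphi|^4_4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\gb}{\bar g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sz}{\mathsf z}
\newcommand{\sfb}{\mathsf b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\CD}{C_{\mathcal D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
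\newcounter{parag}[section]
\newcommand{\para}[1]{\medskip\stepcounter{parag}\noindent\textbf{\thesection.\arabic{parag} #1}}

\begin{document}
\maketitle

\begin{abstract}
We determine the magnetization of the weakly coupled $n$-component $|\varphi|^4$ model on $\Z^4$, for all $n\geq1$, on both sides of the critical point $\nu_c$ and in a weak magnetic field $h$. It solves Landau's cubic equation with logarithmically renormalized coefficients, up to an explicit error. At $\nu_c$, and at fixed coupling, it is asymptotic to a constant times $(h\log h^{-1})^{1/3}$. At $\nu_c-\varepsilon$, the spontaneous magnetization is asymptotic to a constant times $\varepsilon^{1/2}(\log\varepsilon^{-1})^{3/(n+8)}$. The proof combines the renormalization group flow of Bauerschmidt, Brydges and Slade with reflection positivity and Gaussian inequalities.
\end{abstract}

\section{Introduction}

The subject of this paper is the magnetization $m(\nu,h)=\partial_h^+p(\nu,h)$ of the four dimensional $|\varphi|^4$ model. Here $\partial_h^+$ is the right derivative, $h\geq0$, and $p$ is the pressure
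\begin{equation}\label{pressure}
p(\nu,h)=\lim_{N\to\infty}\frac1{|\Lambda_N|}\log\int e^{-\sum_{x\in\Lambda_N}\left[\frac12\varphi_x\cdot(-\Delta\varphi)_x+\frac\nu2|\varphi_x|^2+\frac g4|\varphi_x|^4-h\varphi^1_x\right]}\prod_{x\in\Lambda_N}\ud\varphi_x .
\end{equation}
The spins take values in $\R^n$, $\Lambda_N=\Z^4/L^N\Z^4$, and $(\varphi,-\Delta\varphi)$ is the sum of $|\varphi_x-\varphi_y|^2$ over the edges of $\Lambda_N$. The limit exists and does not depend on $L$ \cite{LPr76}. It is convex in $h$, and $m(\nu,0)$ is the spontaneous magnetization.

Physicists predicted around 1970 that, near the critical point $(\nu_c,0)$, the magnetization follows mean field theory up to powers of logarithms \cite{LK69,WR73,BLZ73}. For the Ising model, Aizenman and Fern\'andez \cite{AF86} showed that the corrections are at most logarithmic; see \cite{Pan26} for recent results of this type. The precise powers have so far been obtained only by the renormalization group (RG), for small $g$. The critical theory with $n=1$ was constructed in \cite{GK85,FMRS87}. The correction to the susceptibility for $\nu>\nu_c$ was proven in \cite{HT87} for $n=1$, and by Bauerschmidt, Brydges and Slade \cite{BBS14} for all $n$. Critical correlation functions and torus scaling limits are treated in \cite{ST16,Par25}. These RG results concern $h=0$ and $\nu\geq\nu_c$.

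The closest earlier work is that of Lohmann \cite{Loh18}, who treated $n=1$, $\nu=\nu_c$ and $h>0$. He proved that $m(\nu_c,h)$ equals a constant times $(h\log h^{-1})^{1/3}$, up to a relative error $\delta$, if $g$ is small \emph{depending on $\delta$}. He left open whether the error tends to zero with $h$ at fixed $g$. To our knowledge, the logarithmic correction to the magnetization has not been proven for $n\geq2$, nor for any $n$ when $\nu<\nu_c$.

We prove an asymptotic equation of state that covers all these cases. Set
\[
\gamma=\frac{n+2}{n+8},\qquad \sfb=\frac{n+8}{16\pi^2}.
\]

\begin{thm}\label{main}
Let $n\geq1$, let $g>0$ be small enough depending on $n$, and let $\nu_c$ be the critical point constructed in \cite{BBS14}. There are constants $\sz=1+O(g)$, $A=(\sfb g)^\gamma(1+O(g))$ and $C,\delta>0$, depending on $n$ and $g$, with the following property. For $\tau\in\R$ and $h\geq0$ with $0<|\tau|+h^{2/3}<\delta$, set $\cL=-\log(|\tau|+h^{2/3})$, and let $\fm=\fm(\tau,h)$ be the largest real solution of
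\begin{equation}\label{eos}
h=\frac{\tau}{A\,\cL^{\gamma}}\,\fm+\frac1{\sfb\,\sz^2\,\cL}\,\fm^3 .
\end{equation}
Then
\begin{equation}\label{mainbound}
\big|m(\nu_c+\tau,h)-\fm(\tau,h)\big|\leq C\,\frac{(\log\cL)^2}{\cL^{1/2}}\;\fm(-|\tau|,h).
\end{equation}
\end{thm}

For $\tau\leq0$, this bounds the relative error uniformly down to $h=0$. Setting $\tau=0$ or $h=0$ gives the following.

\begin{cor}\label{cor}
Let $n\geq1$, fix $g>0$ small, and write $\mathcal E(x)=(\log\log x^{-1})^2(\log x^{-1})^{-1/2}$. As $h\searrow0$ and $\varepsilon\searrow0$,
\begin{align}
m(\nu_c,h)&=\Big(\frac{(n+8)\,\sz^2}{24\pi^2}\,h\log h^{-1}\Big)^{\frac13}\big(1+O(\mathcal E(h))\big),\label{isotherm}\\
m(\nu_c-\varepsilon,0)&=\sz\,(\sfb/A)^{\frac12}\;\varepsilon^{\frac12}\,(\log\varepsilon^{-1})^{\frac3{n+8}}\big(1+O(\mathcal E(\varepsilon))\big).\label{spont}
\end{align}
\end{cor}

In particular, $m(\nu_c,0)=0$, and the $O(n)$ symmetry is broken immediately below the point at which the susceptibility diverges.

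\begin{rem}
The constant $\sz$ is the field strength renormalization of \cite{BBS14,ST16}. It cannot be seen at the accuracy of \cite{Loh18}, but it enters the exact amplitude. For $n=1$, the numerical constant in (\ref{isotherm}) is $3/8\pi^2$, whereas the arXiv version of \cite{Loh18} has $3/16\pi^2$. The difference comes from the value $9\log L/16\pi^2$ quoted there for the one loop coefficient. In the normalization (\ref{pressure}), this coefficient is $9\log L/8\pi^2$; see Lemma \ref{appbeta}.
\end{rem}

\begin{rem}
For $h>0$, the proof gives (\ref{mainbound}) also for the left derivative of $p$, and hence for every limit point of the torus expectations $\la\varphi_0^1\ra_N$. When $\tau>0$ and $h$ is much smaller than $\tau^{3/2}$, (\ref{mainbound}) does not control the relative error. We do not expect the rate in (\ref{mainbound}) to be optimal.
\end{rem}

\begin{rem}
We take from \cite{Loh18} the idea of stopping the \emph{symmetric} RG flow at a scale that depends on $h$, and using it as a black box. The rest of the argument is different: we compute the pressure only to leading order, and never expand around an ordered state. This is why Goldstone modes cause no difficulty. The strategy is in the spirit of the mean field limit of Lebowitz and Penrose \cite{LPe66}. Reflection positivity was used to enforce mean field behavior by Biskup and Chayes \cite{BC03}, and the separation of the zero mode on a torus is central to \cite{MPS23,Par25}.
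\end{rem}

Section \ref{sinput} states the results that we import from the RG, and section \ref{sheur} explains the argument informally. In section \ref{srep}, we derive a representation of the partition function near the critical point. Section \ref{sbounds} contains the bounds on the pressure and the proof of long range order, and Theorem \ref{main} is deduced in section \ref{sproof}. The appendix collects estimates on covariances.

\begin{rem}\label{remconst}
\textbf{Smallness conditions.} We fix $n$ first. Next come the constant $\kappa$ of (\ref{kappa}) and the constant $\CD$ of section \ref{sinput}, and then a large \emph{even} integer $L$. After that, $g$ is taken small, and finally $\tau$ and $h$. Inequalities that hold for small $g$, uniformly in the scale $j$, are used without comment.

\textbf{Notation.} Constants $c,C$, and those implied by $O(\cdot)$ and $\asymp$, may depend on $n$ and $L$, but not on $g,j,N,\tau,h$. We write $O_g$ if dependence on $g$ is allowed. We abbreviate $\Lambda=\Lambda_N$, and write $\bar\varphi_X$ for the average of $\varphi$ over $X$, with $\bar\varphi=\bar\varphi_\Lambda$. A vector $t\in\R^n$ is identified with a constant field.
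\end{rem}

\section{The results of \cite{BBS14}}\label{sinput}

We need the construction of \cite{BBS14}, which rests on \cite{BBS15b,BS15a,BS15b}, only at zero mass and without observable fields.

For a triple $V_j=(g_j,z_j,\nu_j)$, write
\[
V_j(X,\varphi)=\sum_{x\in X}\Big[\tfrac14g_j|\varphi_x|^4+\tfrac12\nu_j|\varphi_x|^2+\tfrac12z_j\,\varphi_x\cdot(-\Delta\varphi)_x\Big].
\]
Given $z_0>-1$, set $\sz=1+z_0$, $g_0=\sz^2g$, $\nu_0=\sz\nu$ and $H=\sz^{1/2}h$. Define
\begin{equation}\label{defY}
Y_N(H)=\int e^{-\frac12(\varphi,-\Delta\varphi)-V_0(\Lambda,\varphi)+H|\Lambda|\bar\varphi^1}\ud\varphi,\qquad q_N=\frac{\log Y_N}{|\Lambda|},\qquad q=\lim_{N\to\infty}q_N .
\end{equation}
We denote the corresponding probability measure by $P_N$ and its expectation by $\la\cdot\ra_N$. Rescaling the field shows that $p(\nu,h)=q(H)+\frac n2\log\sz$, and so
\begin{equation}\label{mq}
m(\nu,h)=\sz^{1/2}\,\partial^+_Hq(H).
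\end{equation}

Let $\lambda(k)=\sum_{i=1}^4(2-2\cos k_i)$. The RG uses the decomposition $(-\Delta_{\Z^4})^{-1}=\sum_{i\geq1}C_i$ of \cite{Bau13}; see also \cite[Chapter 3]{BBS19}. Each $C_i$ is positive semidefinite and translation invariant, and $C_i(x)=0$ for $|x|\geq\frac12L^i$. Put $w_j=\sum_{i\leq j}C_i$ and $\Gamma_j=\sum_{i>j}C_i$. The Fourier bounds of that construction give, for every $s\geq0$,
\begin{equation}\label{fourier}
0\leq\hat w_j(k)\leq cL^{2j},\qquad 0\leq\hat\Gamma_j(k)\leq\frac{c_s}{\lambda(k)\,(1+L^{2j}\lambda(k))^{s}},
\end{equation}
with constants independent of $L$ and $j$. For $j<N$, we regard $w_j$ as a covariance on $\Lambda$, acting on each component, and define the effective action by
\begin{equation}\label{defZ}
Z_j(\varphi)=E_{w_j}\,e^{-V_0(\Lambda,\varphi+\xi)}>0 ,
\end{equation}
where $\xi$ is centered Gaussian with covariance $w_j$. The size of the running coupling is measured by the sequence
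\[
\gb_0=g_0,\qquad\gb_{j+1}=\gb_j-\beta_j\gb_j^2,\qquad\beta_j=(n+8)\sum_x\big(w_{j+1}(x)^2-w_j(x)^2\big).
\]
We write $\fl_j=\log\gb_j^{-1}$. By Lemma \ref{appbeta}, $\gb_j$ is nonincreasing and $\gb_j\asymp(g_0^{-1}+j)^{-1}$.

The torus is paved by blocks $B$ of side $L^j$. A polymer $X$ is a union of blocks, $|X|_j$ is their number, and two polymers touch if their $\ell^\infty$ distance is at most $1$. Fields are measured by
\[
\|\varphi\|_{j,B}=\max_{x\in B}\max_{|\alpha|\leq p_\Phi}L^{j(1+|\alpha|)}|\nabla^\alpha\varphi_x|,\qquad\|\varphi\|_j=\max_B\|\varphi\|_{j,B},
\]
where $\nabla^\alpha$ is a product of $|\alpha|$ lattice derivatives and $p_\Phi$ is a fixed integer. The RG represents the effective action as
\begin{gather}\label{IK}
Z_j(\varphi)=e^{-u_j|\Lambda|}\sum_{X}K_j(X,\varphi)\prod_{B\subset\Lambda\setminus X}I_j(B,\varphi),\\
I_j(B,\varphi)=e^{-V_j(B,\varphi)}\big(1+W_j(B,\varphi)\big).\nonumber
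\end{gather}
Here $W_j$ is a polynomial determined by $V_j$. The activity $K_j$ factorizes over the connected components of $X$, and its values on connected polymers form an element of a Banach space $\mathcal W_j$. At $j=0$, (\ref{IK}) holds with $u_0=0$, $W_0=0$, and $K_0(X)=0$ for $X\neq\emptyset$. The domain $\mathbb D_j$ of the RG map is given by
\begin{equation}\label{domain}
\CD^{-1}\gb_j<g_j<\CD\gb_j,\qquad|z_j|,\ L^{2j}|\nu_j|<\CD\gb_j,\qquad\|K_j\|_{\mathcal W_j}<C_K\gb_j^3 .
\end{equation}

\begin{thm}[\cite{BBS14,BBS15b,BS15a,BS15b}]\label{thmRG}
Let $\CD$ and $L$ be large. There is a $C_K$ such that the following holds for small $g_0$.
\begin{enumerate}
\item For $j+1<N$, there is a smooth map $(V_j,K_j)\mapsto(u_{j+1}-u_j,V_{j+1},K_{j+1})$ on $\mathbb D_j$ that carries (\ref{IK}) from scale $j$ to scale $j+1$. It satisfies
\[
|u_{j+1}-u_j|\leq C\gb_jL^{-4j},\qquad\|K_{j+1}\|_{\mathcal W_{j+1}}\leq\tfrac12C_K\gb_{j+1}^3 .
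\]
For a flow that starts from $(V_0,K_0)$ and stays in the domains, $u_j$ and $V_j$ do not depend on $N>j$.
\item There are coordinates $\check V_j=(\check g_j,\check z_j,\check\mu_j)=T_j(g_j,z_j,L^{2j}\nu_j)$ in which the map takes the form
\begin{equation}\label{flow}
\begin{aligned}
\check g_{j+1}&=\check g_j-\beta_j\check g_j^2+R^g_j,\qquad\check z_{j+1}=\check z_j-\theta_j\check g_j^2+R^z_j,\\
\check\mu_{j+1}&=L^2(1-\gamma\beta_j\check g_j)\check\mu_j+(n+2)L^{2j+2}C_{j+1}(0)\,\check g_j-\xi_j\check g_j^2-\pi_j\check g_j\check z_j+R^\mu_j .
\end{aligned}
\end{equation}
Here $T_j$ is the identity plus a quadratic map with bounded coefficients, $T_0$ is the identity, and $\theta_j,\xi_j,\pi_j$ are bounded. As functions of $(\check V_j,K_j)$, the remainder $R_j$ and the activity $K_{j+1}$ obey
\begin{equation}\label{derivs}
\begin{gathered}
|R_j|\leq B_0\gb_j^3,\qquad\|D_VR_j\|,\ \|D_VK_{j+1}\|\leq B_0\gb_j^2,\\
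\|D_KR_j\|\leq B_0,\qquad\|D_KK_{j+1}\|\leq1,
\end{gathered}
\end{equation}
with $B_0=B_0(L)$. Their second derivatives are $O(\gb_j^{-3})$.
\item On $\mathbb D_j$, for connected $X$ and all $\varphi$,
\begin{align}
|W_j(B,\varphi)|&\leq C\gb_j^2(1+\|\varphi\|_j)^6,\label{Wbound}\\
|K_j(X,\varphi)|&\leq C\gb_j^{\,3+a(|X|_j-16)_+}\exp\big(\ell_0^{-2}|X|_j\|\varphi\|_j^2\big).\label{Kbound}
\end{align}
The number $a\in(0,\frac1{16})$ is an absolute constant. The parameter $\ell_0=\ell_0(L)$ of the norm is as large as we wish if $L$ is large.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{BBS14}]\label{thmcrit}
Let $\CD\geq6$ and $L$ be large. For small $g>0$, there are $z_0=O(g)$ and $\nu_c=O(g)$ such that the flow $(V_j^c,K_j^c)$ that starts from $(g_0,z_0,\nu_0)=(\sz^2g,z_0,\sz\nu_c)$ lies in $\mathbb D_j$ for all $N$ and all $j<N$. It satisfies
\[
g^c_j=\gb_j\big(1+O(\gb_j\fl_j)\big),\qquad|z^c_j|,\ L^{2j}|\nu^c_j|\leq\tfrac12\CD\gb_j .
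\]
The susceptibility diverges as $\nu\searrow\nu_c$.
\end{thm}

From now on, $z_0$ has this value.

\begin{rem}
These statements are weaker than the originals. The RG step and its independence of the volume are in \cite[Section 1.8]{BS15b}. The coordinates $\check V_j$ and the critical flow are in \cite[Sections 3--4]{BBS14}, which follow \cite[Sections 6--8]{BBS15a}. The bound (\ref{Wbound}) follows from the estimate on the sixth degree polynomial $W_j$ in \cite[Section 4]{BS15a}.

The bound (\ref{Kbound}) is the part of the $\mathcal W_j$ norm that involves the fluctuation field regulator; see \cite[Section 1.1]{BS15a} and \cite[Section 1.7]{BS15b}. We do not use the large field part of the norm. The parameter $\ell_0$ is chosen there to make $C_j(0)$ small compared to $\ell_0^2L^{-2j}$, which forces it to grow with $L$. Finally, the critical couplings are bounded by a multiple of $\gb_j$ that does not depend on $\CD$, so the factor $\frac12$ in Theorem \ref{thmcrit} only reflects our choice of $\CD$.
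\end{rem}

\section{Heuristic derivation of the equation of state}\label{sheur}

This section is a guide, and nothing in it is used in the proofs.

\para{Stopping the flow.}
Choose the largest scale $j$ at which the renormalized distance from $\nu_c$ and the rescaled field $L^{3j}H$ are still of order at most $\gb_j$. Then $L^{2j}\approx e^{\cL}$ and $g_j\approx(\sfb\cL)^{-1}$. The remaining field is a constant $t$ plus a fluctuation $\zeta$ with covariance $\Gamma_j$, and both have size $L^{-j}$. Averaging $V_j$ over $\zeta$ gives, up to a constant, the potential
\begin{equation}\label{defU}
U_j(t)=\tfrac14g_j|t|^4+\tfrac12r_j|t|^2,\qquad r_j=\nu_j+(n+2)g_j\Gamma_j(0).
\end{equation}
One finds $r_j\approx\sz\tau(g_j/g_0)^\gamma$, and maximizing $Ht^1-U_j(t)$ leads to (\ref{eos}). The maximum is of order $\gb_j$ per block, so we need the pressure per block to accuracy $o(\gb_j)$.

\para{The two bounds.}
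For a lower bound on the pressure, we may discard large fields and use Jensen's inequality. For an upper bound, reflection positivity allows us to replace $\Z^4$ by a torus with $M^4$ blocks. This costs about $M^{-4}\log M$ per block. On that torus, the interaction is a small perturbation of the nonzero modes as long as $\gb_jM^2$ is small. We therefore take $M$ slightly below $\gb_j^{-1/2}$. Large values of $\zeta$ are excluded by the infrared bound. Large values of $t$ are excluded by the pressure bound at scale $j-1$, so the upper bound is an induction on scales.

\para{The ordered phase.}
An approximate formula for a convex function determines its derivative, but it cannot detect a cusp. To bound $m(\nu,0)$ from below, we show that $|t|$ concentrates near the minimum of $U_j$ on the small torus. Reflection positivity transfers this to cube averages on large tori, and the infrared bound aligns the cubes.

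\section{The effective representation for the pressure}\label{srep}

\para{The flow near the critical trajectory.}
For $\nu=\nu_c+\tau$, we have $\nu_0=\sz\nu_c+y$ with $y=\sz\tau$. Define
\[
\Pi_j=L^{2j}\prod_{i<j}(1-\gamma\beta_i\check g_i^c),\qquad\cJ_j=\{y\in\R:|y|\,\Pi_j\leq\gb_j\}.
\]
The intervals $\cJ_j$ decrease with $j$. By (\ref{flow}), $1-\gamma\beta_i\check g_i^c=(\check g^c_{i+1}/\check g^c_i)^\gamma(1+O(\gb_i^2))$. Since $\sum_{i\geq j}\gb_i^2=O(\gb_j)$, it follows that
\begin{equation}\label{Pi}
\Pi_j=L^{2j}(\check g^c_j/g_0)^\gamma\big(c_\Pi+O(\gb_j)\big),\qquad c_\Pi=1+O(g).
\end{equation}
The next proposition extends the derivative computation of \cite[Section 4]{BBS14} from $y=0$ to $y\in\cJ_j$, of either sign.

\begin{prop}\label{propflow}
If $y\in\cJ_j$ and $N>j$, then $(V_i,K_i)\in\mathbb D_i$ for all $i\leq j$. There is a constant $a_\infty=1+O(g)$ such that, with $r_j$ as in (\ref{defU}),
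\begin{equation}\label{gr}
g_j=\gb_j\big(1+O(\gb_j\fl_j)\big),\qquad L^{2j}r_j=a_\infty\,y\,\Pi_j+O_g(\gb_j^2).
\end{equation}
\end{prop}

\begin{proof}
Primes denote derivatives in $y$. Put $a_j(y)=\check\mu_j'/\Pi_j$ and $B_1=2B_0+B_0^2$. We show by induction that the flow exists up to scale $j$ for $y\in\cJ_j$, and that there
\begin{equation}\label{ind}
|a_j|\leq2,\qquad\|K_j'\|_{\mathcal W_j}\leq B_0\Pi_j\gb_j^2,\qquad|\check g_j'|,\ |\check z_j'|\leq B_1\Pi_j\gb_j^2 .
\end{equation}
At $j=0$, we have $a_0=1$ and the other derivatives vanish.

Assume (\ref{ind}) up to scale $j$. Integrating in $y$ gives
\begin{equation}\label{diff}
|\check\mu_j-\check\mu_j^c|\leq2\gb_j,\qquad|\check g_j-\check g_j^c|+|\check z_j-\check z_j^c|=O(\gb_j^3).
\end{equation}
Since $T_j$ changes the couplings by $O(\gb_j^2)$, Theorems \ref{thmcrit} and \ref{thmRG}(1) show that $(V_j,K_j)\in\mathbb D_j$. By the chain rule and (\ref{derivs}),
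\[
\|K_{j+1}'\|_{\mathcal W_{j+1}}\leq3B_0\Pi_j\gb_j^2,\qquad|\check g'_{j+1}|,\ |\check z'_{j+1}|\leq(2B_1+2B_0+B_0^2)\Pi_j\gb_j^2=3B_1\Pi_j\gb_j^2 .
\]
As $\Pi_{j+1}\gb_{j+1}^2\geq3\Pi_j\gb_j^2$, this advances the last two bounds of (\ref{ind}). The last equation of (\ref{flow}) and (\ref{diff}) give $\check\mu'_{j+1}=L^2(1-\gamma\beta_j\check g_j^c)\check\mu_j'+O(\Pi_j\gb_j^2)$, that is,
\begin{equation}\label{aj}
|a_{j+1}-a_j|\leq C\gb_j^2 .
\end{equation}
Thus $a_{j+1}=1+O(g)$, and the induction is complete. The first claim in (\ref{gr}) follows from (\ref{diff}).

By (\ref{aj}), the limit $a_\infty=\lim_ja_j(0)=1+O(g)$ exists. Let $X_i=(\check V_i,K_i)$. The bounds on second derivatives give $\|X''_{i+1}\|\leq C\|X_i''\|+C\gb_i^{-3}L^{4i}$. Hence $\|X_i''\|\leq B_2^i$ on $\cJ_i$, for some $B_2=B_2(g)\geq L$. Let $y\in\cJ_j$ and $i=\lfloor j\log L/\log B_2\rfloor$. Since $\Pi_j\geq L^j$, we have $|a_i(y)-a_i(0)|\leq L^j|y|\leq\gb_j$. Summing (\ref{aj}) over the scales above $i$, at $y$ and at $0$, we obtain
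\[
|a_j(y)-a_\infty|\leq\gb_j+C\gb_i=O_g(\gb_j).
\]
Therefore $\check\mu_j-\check\mu_j^c=a_\infty y\Pi_j+O_g(\gb_j^2)$.

Finally, let $\check r_j=L^{-2j}\check\mu_j+(n+2)\check g_j\Gamma_j(0)$, which equals $r_j+O(\gb_j^2L^{-2j})$. Since $\Gamma_j=C_{j+1}+\Gamma_{j+1}$, (\ref{flow}) gives $\check r_{j+1}-\check r_j=O(\gb_j^2L^{-2j})$. On the critical trajectory, $\check r_j\to0$, and so $\check r_j^c=O(\gb_j^2L^{-2j})$. Together with (\ref{diff}), this proves the second claim in (\ref{gr}).
\end{proof}

\para{The effective action at small fields.}
Let $\kappa>1$ be the constant fixed in (\ref{kappa}) below. It does not depend on $L$, so we may take $L$ so large that $\ell_0^2\geq2\kappa^2/a$. Our basic error term is
\[
\epsilon_j=\gb_j^2\,\fl_j^3\,L^{-4j}.
\]

\begin{prop}\label{propsf}
If $y\in\cJ_j$, $N>j$ and $\|\varphi\|_j\leq\kappa\,\fl_j^{1/2}$, then
\[
\big|\log Z_j(\varphi)+u_j|\Lambda|+V_j(\Lambda,\varphi)\big|\leq C\epsilon_j|\Lambda| .
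\]
\end{prop}

\begin{proof}
By (\ref{domain}) and (\ref{Wbound}), $|V_j(B,\varphi)|\leq C\gb_j\fl_j^2$ and $|W_j(B,\varphi)|\leq C\gb_j^2\fl_j^3$. Thus $I_j(B,\varphi)\geq\frac12$, and $\sum_B\log I_j(B,\varphi)=-V_j(\Lambda,\varphi)+O(\epsilon_j|\Lambda|)$.

After division by $\prod_BI_j(B,\varphi)$, the sum in (\ref{IK}) is the partition function $\Xi$ of a gas of connected polymers that do not touch. Their activities are $v(X)=K_j(X,\varphi)/\prod_{B\subset X}I_j(B,\varphi)$. By (\ref{Kbound}) and the condition on $\ell_0$,
\[
|v(X)|\leq C\,2^{|X|_j}\,\gb_j^{\,2+a|X|_j}\,\gb_j^{-a|X|_j/2}=C\gb_j^2\big(2\gb_j^{a/2}\big)^{|X|_j}.
\]
At most $C^k$ connected polymers with $k$ blocks contain a given block, so $\sum_{X\supset B}|v(X)|e^{|X|_j}\leq C\gb_j^2$. The Koteck\'y--Preiss criterion \cite{KP86} therefore holds, and gives $|\log\Xi|\leq\sum_X|v(X)|e^{|X|_j}\leq C\gb_j^2L^{-4j}|\Lambda|$.
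\end{proof}

\para{Reflection positivity.}
We use two classical consequences of reflection positivity. The first is Gaussian domination \cite{FSS76}, which holds on even tori for any single site potential. The coefficient of $\frac12(\varphi,-\Delta\varphi)$ in (\ref{defY}) is $\sz\geq\frac12$, so it gives
\begin{equation}\label{GD}
\la e^{(f,\varphi)}\ra_N\leq e^{(f,(-\Delta)^{-1}f)}\qquad\text{if }\textstyle\sum_xf_x=0,
\end{equation}
for all $\nu$ and $H$.

The second is a variant of the chessboard estimate \cite{FILS78}. Fix $N'\geq1$, and pave $\Lambda_N$, $N\geq N'$, by cubes $Q$ of side $b=\frac12L^{N'}$. For a bounded function $\Phi\geq0$ on $\R^n$, let $Y_N[\Phi]$ be the integral (\ref{defY}) with the additional factor $\prod_Q\Phi(\bar\varphi_Q)$.

\begin{lem}\label{lemRP}
For $N\geq N'$, we have $Y_N[\Phi]\leq Y_{N'}[\Phi]^{\,|\Lambda_N|/|\Lambda_{N'}|}$. In particular, $q\leq q_N\leq q_{N'}$.
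\end{lem}

\begin{proof}
Consider a rectangular torus with sides $2bk_1,\dots,2bk_4$, and cut it into $2k_1$ slabs of thickness $b$ orthogonal to the first axis. On each edge between two slabs, write
\[
e^{-\frac\sz2|\varphi_x-\varphi_y|^2}=(2\sz/\pi)^{n/2}\int_{\R^n}e^{-\sz|\varphi_x-\psi|^2}e^{-\sz|\psi-\varphi_y|^2}\ud\psi .
\]
Integrating the spins of one slab produces a real kernel $\mathcal T(\psi,\psi')$ in the auxiliary variables on its two faces. It is symmetric, because the slab and its weight are invariant under reflection. It is Hilbert--Schmidt, because $\operatorname{Tr}\mathcal T^2$ is the integral for $k_1=1$. The integral for general $k_1$ is $\operatorname{Tr}\mathcal T^{2k_1}\leq(\operatorname{Tr}\mathcal T^2)^{k_1}$. Repeat this in the other three directions. The last claim is the case $\Phi=1$.
\end{proof}

\para{Separating the zero mode.}
For $j<N$, let $\Gamma$ be the covariance on $\Lambda$ whose Fourier multiplier is $\hat\Gamma_j(k)$ for $k\neq0$, and $0$ for $k=0$. We write $P_\Gamma$ and $E_\Gamma$ for the centered Gaussian measure with this covariance, and $\zeta$ for its field. Set
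\[
\omega_j=\hat w_j(0),\qquad D_N=|\Lambda|^{n/2}\prod_{k\neq0}\Big(\frac{2\pi}{\lambda(k)}\Big)^{n/2}.
\]
Let $\PP$ be the probability measure on triples $(t,\zeta,\xi)$, with $t\in\R^n$, that is proportional to
\begin{equation}\label{joint}
e^{H|\Lambda|t^1-V_0(\Lambda,t+\zeta+\xi)}\ud t\;P_\Gamma(\mathrm d\zeta)\,P_{w_j}(\mathrm d\xi).
\end{equation}

\begin{prop}\label{propzero}
For all $\nu$ and $H$,
\begin{equation}\label{rep}
Y_N(H)=D_N\,e^{-\frac12H^2\omega_j|\Lambda|}\int_{\R^n}e^{H|\Lambda|t^1}E_\Gamma Z_j(t+\zeta)\ud t .
\end{equation}
Under $\PP$, the field $\varphi=t+\zeta+\xi$ has law $P_N$, and for every $f$,
\begin{equation}\label{subg}
E_{\PP}\,e^{(f,\zeta)}\leq e^{(f,\Gamma f)}.
\end{equation}
If $H=0$, then $\bar\varphi-t$ is centered Gaussian, with variance $\omega_j/|\Lambda|$ in each component.
\end{prop}

\begin{proof}
Write $\xi=\bar\xi+\xi^\perp$. Under the Gaussian measures, $\bar\xi$, $\xi^\perp$ and $\zeta$ are independent, and $\bar\xi$ has variance $\omega_j/|\Lambda|$. The field $\varphi^\perp=\zeta+\xi^\perp$ has covariance $(-\Delta)^{-1}$ on fields of mean zero. If $P$ is its law, then $e^{-\frac12(\varphi,-\Delta\varphi)}\ud\varphi=D_N\ud\bar\varphi\,P(\mathrm d\varphi^\perp)$.

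Substitute $t=\bar\varphi-\bar\xi$ in (\ref{joint}). The density factorizes into $e^{H|\Lambda|\bar\varphi^1-V_0(\Lambda,\bar\varphi+\varphi^\perp)}$ and $e^{-H|\Lambda|\bar\xi^1}$. The second factor has Gaussian mean $e^{\frac12H^2\omega_j|\Lambda|}$. This proves everything except (\ref{subg}).

The density depends on $(\zeta,\xi^\perp)$ only through $\varphi^\perp$. So, conditionally on $\varphi$, the field $\zeta$ is Gaussian under $\PP$, with mean $\Gamma(-\Delta)\varphi$ and covariance $\Gamma-\Gamma(-\Delta)\Gamma\geq0$. By (\ref{GD}), applied to $(-\Delta)\Gamma f$,
\[
\log E_\PP\,e^{(f,\zeta)}\leq\tfrac12\big(f,(\Gamma-\Gamma(-\Delta)\Gamma)f\big)+\big(f,\Gamma(-\Delta)\Gamma f\big)\leq(f,\Gamma f).\qedhere
\]
\end{proof}

\section{Bounds on the pressure}\label{sbounds}

Throughout this section, $y\in\cJ_j$ and $|H|\leq H_j:=\gb_jL^{-3j}$. We write $\gb=\gb_j$, $\fl=\fl_j$ and $M=L^{N-j}$. Let $M_j$ be the largest power of $L$ with $M_j^4\leq\gb^{-2}\fl^{-3}$, and define $N_j$ by $L^{N_j}=L^jM_j$. Then $N_j$ increases with $j$, and
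\begin{equation}\label{Mj}
M_j^2\asymp\gb^{-1}\fl^{-3/2},\qquad\epsilon_j|\Lambda_{N_j}|\asymp1 .
\end{equation}
With $U_j$ as in (\ref{defU}) and $q_*$ as in (\ref{det}), set
\begin{gather*}
\Psi_j(H)=\max_{t\in\R^n}\big[Ht^1-U_j(t)\big],\qquad f_j=q_*-u_j-e_j,\\
e_j=\tfrac14n(n+2)g_j\Gamma_j(0)^2+\tfrac12n\nu_j\Gamma_j(0)+\tfrac12nz_j(-\Delta\Gamma_j)(0).
\end{gather*}
Note that $f_j$ does not depend on $H$. By (\ref{domain}), (\ref{fourier}) and Theorem \ref{thmRG}(1), the maximum is attained at some $|t|\leq CL^{-j}$, and
\begin{equation}\label{sizes}
0\leq\Psi_j(H)\leq C\gb L^{-4j},\qquad|f_j-f_{j-1}|\leq C\gb L^{-4j},\qquad H^2\omega_j\leq C\epsilon_j .
\end{equation}
Our goal is to show that $q$ is close to $f_j+\Psi_j$.

\para{The small field region.}
We first fix $\kappa$.

\begin{lem}\label{lemtail}
There is a $c_*>0$, independent of $L$, $j$ and $N$, such that $Ee^{c_*\|\zeta\|_{j,B}^2}\leq2$ for every block $B$, both under $P_\Gamma$ and under $\PP$.
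\end{lem}

\begin{proof}
Both measures satisfy (\ref{subg}). By (\ref{A1}), each variable $S=L^{j(1+|\alpha|)}\nabla^\alpha\zeta^i_x$ with $|\alpha|\leq p_\Phi+4$ therefore obeys $Ee^{sS}\leq e^{cs^2}$ for all real $s$. Hence $Ee^{c'S^2}\leq2$, and $c,c'$ are independent of $L$. Summation along each coordinate in turn gives, for any function $f$,
\[
\max_{x\in B}|f_x|\leq\sum_{\beta\in\{0,1\}^4}L^{j|\beta|}\,\frac1{|B|}\sum_{x\in B}|\nabla^\beta f_x| .
\]
So $\|\zeta\|_{j,B}$ is at most an $L$-independent constant times a convex combination of the variables $|S|$. The claim follows by Jensen's inequality.
\end{proof}

Define $\kappa>1$ by
\begin{equation}\label{kappa}
c_*(\kappa-1)^2=4n+2,
\end{equation}
and let
\[
\cI=\{t:|t|\leq\fl^{1/2}L^{-j}\},\qquad\cG_B=\{\zeta:\|\zeta\|_{j,B}\leq(\kappa-1)\fl^{1/2}\},\qquad\cG=\bigcap_B\cG_B .
\]
Proposition \ref{propsf} applies to $t+\zeta$ whenever $t\in\cI$ and $\zeta\in\cG$. By Lemma \ref{lemtail},
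\begin{equation}\label{bad}
P_\Gamma(\cG_B^c)\leq2\gb^{4n+2}\quad\text{for all }N,\qquad\PP(\cG^c)\leq2\gb^{4n}\quad\text{for }N=N_j .
\end{equation}

For $t\in\cI$, write $F(\zeta)=V_j(\Lambda,t+\zeta)$. Wick's rule and (\ref{A3}) give, for $N\geq N_j$,
\begin{equation}\label{mean}
E_\Gamma F=|\Lambda|\big(U_j(t)+e_j+O(\gb\,\fl\,M^{-2}L^{-4j})\big)=|\Lambda|\big(U_j(t)+e_j+O(\epsilon_j)\big).
\end{equation}
Since $|\varphi|^4$ is convex, (\ref{domain}) implies that
\begin{equation}\label{convex}
F+\CD\gb\,\Theta\ \text{ is convex},\qquad\text{where }\Theta(\zeta)=\tfrac12\big(\zeta,(L^{-2j}-\Delta)\zeta\big).
\end{equation}
We write $x(k)=(L^{-2j}+\lambda(k))\hat\Gamma_j(k)$, $k\neq0$, for the eigenvalues of $(L^{-2j}-\Delta)\Gamma$ on fields of mean zero.

\para{The lower bound.}
We use Royen's Gaussian correlation inequality \cite{Roy14}. It states that any two closed, convex, symmetric sets are positively correlated under a centered Gaussian measure.

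\begin{prop}\label{proplower}
We have $q(H)\geq f_j+\Psi_j(H)-C\epsilon_j$.
\end{prop}

\begin{proof}
Let $N\geq N_j$ and $t\in\cI$. Let $\mu$ be $P_\Gamma$ conditioned on $\cG$, and put $\mathcal S=-\log P_\Gamma(\cG)$. The sets $\cG_B$ are convex and symmetric, so Royen's inequality and (\ref{bad}) give $\mathcal S\leq\gb^3M^4$. By the positivity of $Z_j$, Proposition \ref{propsf} and Jensen's inequality,
\begin{equation}\label{jensen}
\log E_\Gamma Z_j(t+\zeta)\geq-u_j|\Lambda|-C\epsilon_j|\Lambda|-\mathcal S-E_\mu F .
\end{equation}

It remains to compare $E_\mu F$ with $E_\Gamma F$. The sublevel sets of an even convex function are convex and symmetric. By Royen's inequality, such a function has a smaller mean under $\mu$ than under $P_\Gamma$. Both measures are symmetric, so the same holds for every convex polynomial; this is also a case of a theorem of Harg\'e \cite{Har04}. By (\ref{convex}),
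\[
E_\mu F\leq E_\Gamma F+\CD\gb\,(E_\Gamma\Theta-E_\mu\Theta).
\]
For $s>0$, Jensen's inequality gives
\[
-sE_\mu\Theta\leq\mathcal S+\log E_\Gamma e^{-s\Theta}=\mathcal S-\frac n2\sum_{k\neq0}\log(1+sx(k)).
\]
Now use $E_\Gamma\Theta=\frac n2\sum_{k\neq0}x(k)$, the inequality $\log(1+x)\geq x-x^{3/2}$ for $x\geq0$, and (\ref{A2}). With $s=\gb^2$, we obtain
\[
E_\Gamma\Theta-E_\mu\Theta\leq s^{-1}\mathcal S+Cs^{1/2}M^4\leq C\gb M^4 .
\]
Together with (\ref{mean}), this shows that the right side of (\ref{jensen}) is at least $-|\Lambda|(u_j+e_j+U_j(t)+C\epsilon_j)$.

Insert this into (\ref{rep}), restrict the integral to $\cI$, and let $N\to\infty$. The maximizer in $\Psi_j(H)$ lies in the interior of $\cI$. The claim follows from Laplace's principle, (\ref{det}) and (\ref{sizes}).
\end{proof}

\para{The upper bound.}
The following lemma is a simple consequence of Talagrand's transport inequality \cite{Tal96}; compare its dual form in \cite{BG99}.

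\begin{lem}\label{lemtal}
Let $X$ be a standard Gaussian vector, and let $G$ be a polynomial whose Hessian is everywhere at least $-\frac12$. Then
\[
\log Ee^{-G(X)}\leq-EG(X)+E|\nabla G(X)|^2 .
\]
\end{lem}

\begin{proof}
Let $X'$ have density $e^{-G}/Ee^{-G}$ with respect to the law of $X$, and let $\mathcal S$ be the relative entropy. Then $\log Ee^{-G(X)}=-EG(X')-\mathcal S$. Talagrand's inequality provides a coupling with $\frac12E|X'-X|^2\leq\mathcal S$. By Taylor's formula,
\begin{align*}
-G(X')&\leq-G(X)+|\nabla G(X)|\,|X'-X|+\tfrac14|X'-X|^2\\
&\leq-G(X)+|\nabla G(X)|^2+\tfrac12|X'-X|^2 .
\end{align*}
Take expectations.
\end{proof}

\begin{lem}\label{leminside}
Let $N=N_j$. For every measurable $S\subset\cI$,
\[
Y_N(H)\,\PP(t\in S,\ \zeta\in\cG)\leq C\gb^{-n/2}\exp\Big(|\Lambda|\big(f_j+\sup_{t\in S}[Ht^1-U_j(t)]\big)\Big).
\]
\end{lem}

\begin{proof}
Fix $t\in\cI$. By Proposition \ref{propsf} and (\ref{Mj}),
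\[
E_\Gamma\big[1_\cG\,Z_j(t+\zeta)\big]\leq Ce^{-u_j|\Lambda|}\,E_\Gamma e^{-F}.
\]
By (\ref{convex}) and (\ref{A2}), the Hessian of $X\mapsto F(\Gamma^{1/2}X)$ is at least $-\CD\gb\max_kx(k)\geq-C\gb M^2\geq-\frac12$. So Lemma \ref{lemtal} gives
\[
\log E_\Gamma e^{-F}\leq-E_\Gamma F+E_\Gamma(\nabla F,\Gamma\nabla F).
\]

We have $\nabla F=v+z_j(-\Delta\zeta)$, where $v_x=g_j|t+\zeta_x|^2(t+\zeta_x)+\nu_j(t+\zeta_x)$. The mean of $v$ is a constant field, which $\Gamma$ annihilates. Wick's rule, with $|t|^2\leq\fl L^{-2j}$ and $|\Gamma_{xy}|\leq CL^{-2j}$, gives
\[
|\operatorname{Cov}(v^i_x,v^i_y)|\leq C\gb^2\fl^2L^{-4j}|\Gamma_{xy}|.
\]
Therefore, by (\ref{A2}) and (\ref{Mj}),
\begin{align*}
E_\Gamma(\nabla F,\Gamma\nabla F)&\leq C\gb^2\fl^2L^{-4j}\sum_{k\neq0}\hat\Gamma_j(k)^2+C\gb^2\sum_{k\neq0}\lambda(k)^2\hat\Gamma_j(k)^2\\
&\leq C\gb^2\fl^2M^4\log M\leq C .
\end{align*}
With (\ref{mean}), we conclude that $E_\Gamma[1_\cG Z_j(t+\zeta)]\leq Ce^{-|\Lambda|(u_j+e_j+U_j(t))}$.

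Now integrate over $t\in S$, with the weight and normalization of (\ref{rep}). By (\ref{det}), $D_N\operatorname{vol}(\cI)\leq Ce^{q_*|\Lambda|}M^n\fl^{n/2}\leq C\gb^{-n/2}e^{q_*|\Lambda|}$.
\end{proof}

\begin{prop}\label{propupper}
For $N=N_j$,
\begin{align}
Y_N(H)\,\PP(t\notin\cI)&\leq\gb^{4n}e^{|\Lambda|f_j},\label{outside}\\
Y_N(H)&\leq\gb^{-n}e^{|\Lambda|(f_j+\Psi_j(H))}.\label{upper}
\end{align}
\end{prop}

\begin{proof}
We use induction on $j$. Let $H'=2\sqrt n\,H_j$. We first claim that
\begin{equation}\label{apriori}
q_{N_j}(H')\leq f_j+C\gb L^{-4j}.
\end{equation}

If $j\geq1$, then $H'\leq H_{j-1}$, since $L$ is large, and $y\in\cJ_{j-1}$. By Lemma \ref{lemRP} and (\ref{upper}) at scale $j-1$,
\[
q_{N_j}(H')\leq q_{N_{j-1}}(H')\leq f_{j-1}+\Psi_{j-1}(H')+n\,\fl_{j-1}|\Lambda_{N_{j-1}}|^{-1}.
\]
So (\ref{apriori}) follows from (\ref{Mj}) and (\ref{sizes}). Its constant does not grow with $j$, because (\ref{upper}) contains no unspecified constant.

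If $j=0$, we use $\frac14g_0|\varphi_x|^4+\frac12\nu_0|\varphi_x|^2-H'\varphi^1_x\geq g_0|\varphi_x|^2-Cg_0$ and $\sum_x|\varphi_x|^2\geq|\Lambda||\bar\varphi|^2$. The remaining integral is Gaussian, and we get
\[
Y_N(H')\leq D_N\,\sz^{-n(|\Lambda|-1)/2}\,e^{Cg_0|\Lambda|}\big(\pi/(g_0|\Lambda|)\big)^{n/2}.
\]
This gives (\ref{apriori}), by (\ref{det}), $z_0=O(g_0)$, $f_0=q_*+O(g_0)$ and $g_0|\Lambda_{N_0}|\geq\fl_0$.

For $t\notin\cI$, we have
\[
e^{H|\Lambda|t^1}\leq e^{-\gb\,\fl^{1/2}M^4}e^{2H_j|\Lambda||t|}\leq e^{-\gb\,\fl^{1/2}M^4}\sum_{i=1}^n\sum_\pm e^{\pm H'|\Lambda|t^i}.
\]
The function $t\mapsto E_\Gamma Z_j(t+\zeta)$ is positive and $O(n)$ invariant. So (\ref{rep}), applied at $H$ and at $H'$, and (\ref{apriori}) yield
\begin{align*}
Y_N(H)\,\PP(t\notin\cI)&\leq2n\,e^{-\gb\,\fl^{1/2}M^4}e^{\frac12H'^2\omega_j|\Lambda|}\,Y_N(H')\\
&\leq2n\,e^{(C-\fl^{1/2})\gb M^4}e^{|\Lambda|f_j}.
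\end{align*}
Since $\gb M^4\geq c\,\gb^{-1}\fl^{-3}$, this implies (\ref{outside}) for small $g$.

Finally, (\ref{bad}), Lemma \ref{leminside} with $S=\cI$, and (\ref{outside}) give
\[
\tfrac12Y_N(H)\leq Y_N(H)\,\PP(\cG)\leq\big(C\gb^{-n/2}+\gb^{4n}\big)e^{|\Lambda|(f_j+\Psi_j(H))}.
\]
This implies (\ref{upper}) for small $g$.
\end{proof}

Set $\delta_j=\gb_j^{1/2}\fl_j^2$. By Lemma \ref{lemRP}, $q\leq q_{N_j}$. Propositions \ref{proplower} and \ref{propupper}, with (\ref{Mj}), therefore show that
\begin{equation}\label{twosided}
\big|q(H)-f_j-\Psi_j(H)\big|\leq C\delta_j^2\,\gb_jL^{-4j}\qquad\text{for }y\in\cJ_j,\ |H|\leq H_j .
\end{equation}

\para{Long range order.}
We now treat $H=0$ in the ordered phase.

\begin{prop}\label{proplro}
For every $c_0>0$, there are $C_1$ and $j_0$ with the following property. Let $j\geq j_0$ and $y\in\cJ_j$, and suppose that $r_j<0$ and $t_*:=(-r_j/g_j)^{1/2}\geq c_0L^{-j}$. Then, with $d=C_1\delta_jL^{-j}$,
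\[
P_N\big(|\bar\varphi|\geq t_*-3d\big)\geq\tfrac14\quad\text{at $H=0$, for all }N\geq N_j,\qquad\text{and}\qquad\partial_H^+q(0)\geq t_*-3d .
\]
\end{prop}

\begin{proof}
Let $H=0$. We take $j_0$ so large, depending on $C_1$, that $3d<t_*$. Pave the tori by cubes $Q$ of side $b=\frac12L^{N_j}$, and call $Q$ \emph{bad} if $|\bar\varphi_Q|\leq t_*-2d$. By (\ref{Mj}), $b^2d^2\geq cC_1^2\fl^{5/2}$.

\emph{Step 1: the torus $\Lambda=\Lambda_{N_j}$.} By Proposition \ref{proplower} and (\ref{Mj}),
\begin{equation}\label{Ylow}
Y_{N_j}(0)\geq e^{|\Lambda|q(0)}\geq c\,e^{|\Lambda|(f_j+\Psi_j(0))}.
\end{equation}
If $|t|\leq t_*-d$, then
\[
|\Lambda|\big(U_j(t)+\Psi_j(0)\big)=\tfrac14|\Lambda|g_j(|t|^2-t_*^2)^2\geq\tfrac14|\Lambda|g_jt_*^2d^2\geq c\,c_0^2C_1^2\,\fl .
\]
For large $C_1$, Lemma \ref{leminside}, (\ref{bad}), (\ref{outside}) and (\ref{Ylow}) thus give $\PP(|t|\leq t_*-d)\leq C\gb^{4n}$.

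Next, $\bar\varphi_Q-t=(\bar\varphi_Q-\bar\varphi)+(\bar\varphi-t)$. Each component of each of the two terms is sub-Gaussian with variance parameter $O(b^{-2})$. For the first term, this follows from (\ref{GD}) and (\ref{A4}); for the second, from Proposition \ref{propzero}. Hence $\PP(|\bar\varphi_Q-t|>d)\leq Ce^{-cb^2d^2}\leq\gb^{4n}$. The torus has $16$ cubes, and so
\begin{equation}\label{somebad}
P_{N_j}(\text{some cube is bad})\leq C\gb^{4n}.
\end{equation}

\emph{Step 2: larger tori.} Let $\Phi(\bar\varphi_Q)=\gb^{-n/4}$ if $Q$ is bad, and $\Phi(\bar\varphi_Q)=1$ otherwise. By (\ref{somebad}), (\ref{upper}) and the second inequality in (\ref{Ylow}),
\[
Y_{N_j}[\Phi]\leq C\,Y_{N_j}(0)\leq C\gb^{-n}e^{|\Lambda_{N_j}|q(0)}.
\]
Let $N\geq N_j$ and $k=|\Lambda_N|/|\Lambda_{N_j}|$, so that $\Lambda_N$ has $16k$ cubes. Lemma \ref{lemRP} and $q_N\geq q$ give $\la\prod_Q\Phi(\bar\varphi_Q)\ra_N\leq(C\gb^{-n})^k$. By Jensen's inequality and translation invariance,
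\[
16k\cdot\tfrac n4\,\fl\cdot P_N(Q\text{ is bad})\leq k\,(n\fl+C).
\]
Hence $P_N(Q\text{ is bad})\leq\frac12$. By (\ref{GD}) and (\ref{A4}) again, $P_N(|\bar\varphi_Q-\bar\varphi|>d)\leq\frac14$, uniformly in $N$. This proves the first claim.

\emph{Step 3.} The passage to the spontaneous magnetization follows Griffiths \cite{Gri66}. By $O(n)$ invariance, for each $\epsilon>0$, the event $\{\bar\varphi^1\geq(1-\epsilon)(t_*-3d)\}$ has probability bounded below uniformly in $N$. Since $Y_N(H)/Y_N(0)=\la e^{H|\Lambda|\bar\varphi^1}\ra_N$, with the expectation at zero field, we get $q(H)-q(0)\geq(1-\epsilon)(t_*-3d)H$ for all $H>0$.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

We now fix $g$, and allow all constants to depend on it. Define
\[
A=\frac{(\sfb g_0)^\gamma}{a_\infty c_\Pi}=(\sfb g)^\gamma(1+O(g)).
\]

\para{The choice of scale.}
Given small $(\tau,h)\neq(0,0)$ with $h\geq0$, let $j$ be the largest integer such that $y=\sz\tau\in\cJ_j$ and $H=\sz^{1/2}h\leq\frac12H_j$. Then
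\begin{equation}\label{scale}
|y|\,\Pi_j/\gb_j+H/H_j\asymp1 .
\end{equation}
By (\ref{Pi}) and Lemma \ref{appbeta}, $\Pi_j/\gb_j\asymp j^{1-\gamma}L^{2j}$ and $H_j^{-1}\asymp jL^{3j}$. So $j\to\infty$ as $(\tau,h)\to(0,0)$, and $\cL=2j\log L+O(\log j)$. Lemma \ref{appbeta} and Proposition \ref{propflow} now give
\begin{equation}\label{couplings}
g_j=\frac{1+O(\gb_j\fl_j)}{\sfb\cL},\qquad r_j=\frac{\sz\tau}{A\cL^\gamma}+O(\gb_j^2\fl_jL^{-2j}),\qquad\delta_j\asymp\frac{(\log\cL)^2}{\cL^{1/2}}.
\end{equation}

For $\rho\in\R$ and $\eta\geq0$, let $s(\rho,\eta)\geq0$ be the largest real root of $s^3+\rho s=\eta$. This function is continuous, and $3s^2+\rho>0$ unless $(\rho,\eta)=(0,0)$. Hence $s$ is Lipschitz on compact subsets of $\{\eta\geq0\}\setminus\{(0,0)\}$. Put
\[
\rho=\frac{L^{2j}r_j}{g_j},\qquad\eta=\frac{L^{3j}H}{g_j},\qquad\rho'=L^{2j}\sfb\cL\,\frac{\sz\tau}{A\cL^\gamma},\qquad\eta'=L^{3j}\sfb\cL\,H .
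\]
By the definitions of $\Psi_j$ and $\fm$,
\begin{equation}\label{roots}
\partial^+_H\Psi_j(H)=L^{-j}s(\rho,\eta),\qquad\fm(\tau,h)=\sz^{1/2}L^{-j}s(\rho',\eta').
\end{equation}
By (\ref{gr}), (\ref{scale}) and (\ref{couplings}), $|\rho|+\eta\asymp1$ and $|\rho-\rho'|+|\eta-\eta'|\leq C\gb_j\fl_j$. Therefore
\begin{equation}\label{compare}
|s(\rho,\eta)-s(\rho',\eta')|\leq C\delta_j,\qquad\fm(-|\tau|,h)\asymp L^{-j}.
\end{equation}

\para{Proof of Theorem \ref{main}.}
Keep $j$ and $y$ fixed, and let $\Delta H=\delta_jH_j$. The functions $q$ and $\Psi_j$ are convex, and $H+\Delta H\leq H_j$. By (\ref{twosided}),
\begin{align*}
\partial_H^+q(H)\leq\frac{q(H+\Delta H)-q(H)}{\Delta H}&\leq\partial^+_H\Psi_j(H+\Delta H)+C\delta_jL^{-j}\\
&\leq L^{-j}\big(s(\rho,\eta)+C\delta_j\big).
\end{align*}

If $H\geq\Delta H$, the backward difference quotient shows in the same way that both one-sided derivatives of $q$ at $H$ are at least $L^{-j}(s(\rho,\eta)-C\delta_j)$.

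If $0\leq H<\Delta H$, then $\eta\leq C\delta_j$. Hence $|\rho|\geq c$ and $s(\rho,\eta)\leq s(\rho,0)+C\delta_j$. By convexity, it suffices to show that
\[
\partial_H^+q(0)\geq L^{-j}\big(s(\rho,0)-C\delta_j\big).
\]
For $\rho>0$, this holds because $s(\rho,0)=0$ and $q$ is even and convex. For $\rho<0$, we have $L^{-j}s(\rho,0)=t_*\geq cL^{-j}$, and it follows from Proposition \ref{proplro}.

In all cases, $|\partial^+_Hq(H)-L^{-j}s(\rho,\eta)|\leq C\delta_jL^{-j}$. With (\ref{mq}), (\ref{roots}) and (\ref{compare}), this gives
\[
|m(\nu_c+\tau,h)-\fm(\tau,h)|\leq C\delta_j\,\fm(-|\tau|,h),
\]
which is (\ref{mainbound}) by (\ref{couplings}).\qed

\medskip
Corollary \ref{cor} follows by solving (\ref{eos}). At $\tau=0$, we have $\cL=\frac23\log h^{-1}$. At $h=0$ and $\tau=-\varepsilon$, we have $\cL=\log\varepsilon^{-1}$, and $\frac12(1-\gamma)=\frac3{n+8}$.

\appendix
\section{Estimates for the covariance}

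Sums over $k$ run over the dual torus of $\Lambda_N$, represented in $[-\pi,\pi]^4$, where $\lambda(k)\asymp|k|^2$. We write $\int$ for the integral over $[-\pi,\pi]^4$ against $\mathrm d^4k/(2\pi)^4$.

The determinant asymptotics of Chinta, Jorgenson and Karlsson \cite{CJK10} state that $\sum_{k\neq0}\log\lambda(k)=|\Lambda|\int\log\lambda+2\log L^N+O(1)$. Hence
\begin{equation}\label{det}
D_N\asymp L^{nN}e^{q_*|\Lambda|},\qquad q_*=\frac n2\int\log\frac{2\pi}{\lambda}.
\end{equation}

\begin{lem}
Let $N>j$ and $M=L^{N-j}$. For each integer $i\geq0$, there is a constant $c_i$, independent of $L$, such that
\begin{equation}\label{A1}
\frac1{|\Lambda|}\sum_{k\neq0}\lambda^i\hat\Gamma_j\leq c_iL^{-2j(1+i)},\qquad\int\lambda^i\hat\Gamma_j\leq c_iL^{-2j(1+i)}.
\end{equation}
With $x=(L^{-2j}+\lambda)\hat\Gamma_j$, we have
\begin{equation}\label{A2}
\begin{gathered}
\max_{k\neq0}x\leq CM^2,\qquad\sum_{k\neq0}x^{3/2}\leq CM^4,\\
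\sum_{k\neq0}\hat\Gamma_j^2\leq CL^{4j}M^4\log M,\qquad\sum_{k\neq0}\lambda^2\hat\Gamma_j^2\leq CM^4,
\end{gathered}
\end{equation}
and, for $i=0,1$,
\begin{equation}\label{A3}
\Big|\frac1{|\Lambda|}\sum_{k\neq0}\lambda^i\hat\Gamma_j-\int\lambda^i\hat\Gamma_j\Big|\leq CL^{-2N(1+i)}.
\end{equation}
If $Q\subset\Lambda$ is a cube of side $b$ and $f=|Q|^{-1}1_Q-|\Lambda|^{-1}$, then
\begin{equation}\label{A4}
(f,(-\Delta)^{-1}f)\leq Cb^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Write $k=L^{-j}k'$ with $k'\in\frac{2\pi}M\Z^4$. By (\ref{fourier}), $\hat\Gamma_j(k)\leq c_s'L^{2j}|k'|^{-2}(1+|k'|^2)^{-s}$. For large $s$, the sum
\[
M^{-4}\sum_{k'\neq0}|k'|^{-r}(1+|k'|^2)^{-s}
\]
is bounded uniformly in $M$ if $r<4$, and is $O(\log M)$ if $r=4$. The corresponding integral converges for $r<4$. This proves (\ref{A1}) and (\ref{A2}).

For (\ref{A3}), write $\hat\Gamma_j=\hat\Gamma_{N-1}+(\hat w_{N-1}-\hat w_j)$. The first term is controlled by (\ref{A1}) at scale $N-1$. The kernel of $\lambda^i(\hat w_{N-1}-\hat w_j)$ has range less than $L^N$, so its average over all $k$ equals its integral. The omitted term $k=0$ vanishes if $i=1$, and is $O(L^{2N}/|\Lambda|)$ if $i=0$.

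For (\ref{A4}), the momenta $0<|k|\leq b^{-1}$ contribute at most $|\Lambda|^{-1}\sum_{0<|k|\leq1/b}\lambda^{-1}\leq Cb^{-2}$, because $|\hat f|\leq1$. The others contribute at most $Cb^2\|f\|_2^2\leq Cb^{-2}$.
\end{proof}

\begin{lem}\label{appbeta}
We have $0\leq\beta_j\leq C$ and $\sum_{i<j}\beta_i=2\sfb\,j\log L+O(1)$. For small $g_0$,
\[
\gb_j\asymp(g_0^{-1}+j)^{-1},\qquad\gb_j^{-1}=g_0^{-1}+2\sfb\,j\log L+O(\log(2+j)).
\]
\end{lem}

\begin{proof}
By Parseval's identity, $\sum_{i<j}\beta_i=(n+8)\int\hat w_j^2$, which is nondecreasing in $j$. By (\ref{fourier}), the region $|k|\leq L^{-j}$ contributes $O(1)$ to the integral. In its complement, $\hat w_j^2=\lambda^{-2}(1+O(L^{-2j}|k|^{-2}))$. Hence
\[
\int\hat w_j^2=\frac{2\pi^2}{(2\pi)^4}\,j\log L+O(1)=\frac{j\log L}{8\pi^2}+O(1),
\]
which proves the claims on $\beta_j$. The recursion for $\gb_j$ gives $0\leq\gb_{j+1}^{-1}-\gb_j^{-1}-\beta_j\leq C\gb_j$. Summing the lower bound shows that $\gb_j\leq C(g_0^{-1}+j)^{-1}$. Summing the upper bound then completes the proof.
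\end{proof}

\end{document}
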